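\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assum}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\def\E{\mathbb E}\def\R{\mathbb R}\def\dbF{\mathbb F}\def\dbS{\mathbb S}
\def\cF{\mathcal F}\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cP{\mathcal P}
\def\cC{\mathcal C}\def\cA{\mathcal A}\def\cE{\mathcal E}\def\cR{\mathcal R}
\def\pa{\partial}\def\si{\sigma}\def\g{\gamma}\def\e{\varepsilon}
\def\d{\delta}\def\D{\Delta}\def\a{\alpha}\def\tr{\operatorname{tr}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\begin{document}

\title{\bf Global Well-posedness of Master Equations with Volatility Control and Common Noise}
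\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider mean field games with a controlled, uniformly nondegenerate idiosyncratic volatility and a state dependent common noise. For smooth data, we prove that the master equation has a unique classical solution in any dimension and on any time horizon, under either Lasry-Lions monotonicity or first order displacement monotonicity. The main step is an Evans-Krylov type estimate for fully nonlinear backward SPDEs. Its proof is probabilistic, and it also yields classical solutions for a class of stochastic HJB equations with controlled diffusion.
\end{abstract}

\noindent{\bf Keywords.} Mean field games, master equation, volatility control, common noise, backward SPDEs, Evans-Krylov estimate

\medskip
\noindent{\it 2020 AMS Mathematics subject classification:} 35Q89, 49N80, 60H15, 35K55, 91A16

\section{Introduction}

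Mean field games (MFGs), due to Huang-Malham\'e-Caines \cite{HMC} and Lasry-Lions \cite{LL}, describe equilibria among a continuum of small players. The value of such a game, as a function of time, individual state and population law, solves the master equation. When the players control only their drift, global classical solutions are known under Lasry-Lions monotonicity, see Cardaliaguet-Delarue-Lasry-Lions \cite{CDLL}, Carmona-Delarue \cite{CD} and Chassagneux-Crisan-Delarue \cite{CCD}, and under displacement monotonicity, see Gangbo-M\'esz\'aros-Mou-Zhang \cite{GMMZ}.

Much less is known when the volatility is controlled. Equilibria have been studied by Lacker \cite{Lacker} and Jackson-Tangpi \cite{JT}, and the MFG system without common noise by Chowdhury-Jakobsen-Krupski \cite{CJK} and Ignazio-Ricciardi \cite{IR}. For the master equation, the closest results are those of Mou-Zhang-Zhou. In \cite{MZZlocal} they construct classical solutions with common noise on short time intervals. In \cite{MZZ} they obtain global solutions under Lasry-Lions monotonicity, without common noise. For the displacement case, \cite{MZZ} proposes a second order monotonicity condition, shows that it is strictly stronger than the usual one, and leaves the global theory for later work.

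The combination of volatility control and common noise raises a difficulty that neither has alone. The value of a player now solves the stochastic HJB equation of Peng \cite{Peng}, a backward SPDE which is fully nonlinear in the Hessian. The equilibrium volatility is a function of this Hessian, so a local solution can be continued only if the Hessian stays regular. For deterministic equations this is the theorem of Evans \cite{Evans} and Krylov \cite{Krylov}. Its proof uses a Harnack inequality in all the variables of the solution, and none is available in the path of the common noise. Fully nonlinear stochastic HJB equations have weak and viscosity theories, see Qiu \cite{Qiu1,Qiu2}, while the Schauder theory covers linear and semilinear equations, see Li-Tang-Ye \cite{LTY}. We know of no earlier estimate of Evans-Krylov type for them.

This paper has three results. The main one, Theorem \ref{thm-main}, is the global classical well-posedness of the master equation with volatility control and common noise, under either of the two standard kinds of monotonicity. In the displacement case the Hamiltonian may be non-separable, and the first order condition of \cite{JT} suffices. The second, Theorem \ref{thm-criterion}, assumes no monotonicity: a solution can be continued exactly as long as the equilibrium flow is Lipschitz continuous in the initial law. Both rest on the third, Theorem \ref{thm-EK}, an a priori estimate for concave, uniformly parabolic backward SPDEs. The Hessian is always bounded, and all higher spatial derivatives are bounded as soon as the solution itself has a modulus of continuity in time, in a conditional mean sense.

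Here is the idea of that estimate. Along the optimal trajectory the Hessian is, up to small errors, a bounded matrix submartingale. Its quadratic variation must therefore be small on at least one of many well separated time scales. On such a scale the trajectory is almost Gaussian. Conditioning on the \emph{idiosyncratic} noise then shows that the Hessian is close to a difference quotient of the gradient. Difference quotients inherit the continuity of the solution, so the Hessian at the start of that scale was almost known in advance. By concavity and ellipticity, this forces the quadratic variation to be small on all finer scales together, and regularity follows. To obtain the required continuity from Lasry-Lions monotonicity, we cross a short time layer near the possible blow-up time by the Krylov-Safonov estimate, and use the smoothness of the local solution outside that layer.

Several ingredients are borrowed. The use of the equation to turn one-sided bounds on second derivatives into two-sided ones comes from \cite{Evans,Krylov}; see also Caffarelli-Silvestre \cite{CS}. The passage from small quadratic variation to derivative bounds is familiar for quadratic BSDE systems, see Harter-Richou \cite{HR} and Jackson \cite{Jackson}. The monotonicity computations are those of \cite{LL,JT}, and the passage from $W_2$ to $W_1$ estimates follows \cite{GMMZ}. Local existence is quoted from \cite{MZZlocal}. We do not treat common noise coefficients that depend on the control or on the law, and we do not optimize the smoothness of the data.

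Section \ref{sect-setting} contains the setting and the main results. Section \ref{sect-EK} proves the estimate for backward SPDEs, Section \ref{sect-criterion} the continuation criterion, and Section \ref{sect-global} the global well-posedness. Section \ref{sect-HJB} applies the estimate to stochastic HJB equations with path dependent costs. One technical proof is deferred to Section \ref{sect-appendix}.

\medskip
\noindent{\bf Some notational conventions.}
\begin{itemize}
\item $|\cdot|$ is the Euclidean norm of a vector or tensor, $\dbS^d$ is the set of symmetric matrices, and $M:M':=\tr(M^\top M')$. The $k$-th column of a volatility matrix $\si$ is $\si_k$.
\item For a function $\varphi$ of $x$, $\|\varphi\|_n:=\sum_{j=0}^n\sup_x|\pa_x^j\varphi|$. We write $\nabla_r\varphi$ for $\pa_x\varphi$ with each $\pa_{x_i}\varphi(x)$ replaced by $[\varphi(x+re_i)-\varphi(x)]/r$.
\item A modulus is a concave nondecreasing function $\varpi:[0,\infty)\to[0,\infty)$ with $\varpi(0+)=0$.
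\item The constants $C,c>0$ may change from line to line.
\end{itemize}

\section{Preliminaries and main results}\label{sect-setting}

We work on a product of two filtered probability spaces. The first carries a $d$-dimensional Brownian motion $B^0$, the common noise, with its filtration $\dbF^0$. The second carries a $d$-dimensional Brownian motion $B^1$, and its filtration $\dbF^1$ is generated by $B^1$ and an independent atomless $\si$-algebra $\cF_0^1$. Let $\dbF$ be the completed product filtration, $B:=(B^0,B^1)$ and $\E_t:=\E[\,\cdot\,|\cF_t]$.

Let $\cP_2$ be the set of laws on $\R^d$ with finite second moment, $W_p$ the Wasserstein distance, and $\pa_\mu U(\mu,\tilde x)$ the Lions derivative. Derivatives ``in $(x,\mu)$'' include those in the extra variables $\tilde x,\bar x,\dots$ created by $\pa_\mu$. We write $U\in\cC_b^\infty$ if $U(t,x,\mu)$ has derivatives of all orders, uniformly continuous on bounded sets, and each of its derivatives in $(x,\mu)$ of order at least one is bounded. Thus $U$ and $\pa_tU$ may grow linearly. We use freely the It\^o formula along conditional laws \cite[Section 4.3]{CD} and the It\^o-Wentzell formula \cite{Kunita}.

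\subsection{The game and its master equation}

Let $A$ be a domain in a Euclidean space. A \emph{flow} is an $\dbF^0$-progressively measurable $\cP_2$-valued process $m$ with $\sup_s\E\int|x|^2m_s(dx)<\infty$. Given a flow on $[t,T]$, a player has dynamics and cost
\begin{align*}
dX_s&=b(X_s,\a_s,m_s)ds+\si^1(X_s,\a_s,m_s)dB^1_s+\si^0(X_s)dB^0_s,\qquad X_t=\xi\in\mathbb L^2(\cF_0),\\
J(m;X,\a)&:=\E\Big[g(X_T,m_T)+\int_t^Tf(X_s,\a_s,m_s)ds\Big].
\end{align*}
The pair $(X,\a)$ is \emph{admissible} if $\a$ is $A$-valued and $\dbF$-progressively measurable, the drift is a bounded process, and the costs are integrable. We call $(m,X,\a)$ a \emph{mean field equilibrium} (MFE) at $(t,\xi)$ if $(X,\a)$ minimizes $J(m;\cdot)$ among admissible pairs starting from $\xi$, and $m_s=\cL_{X_s|\cF^0_s}$ for all $s$.

For $(p,\g)\in\R^d\times\dbS^d$, set
\[
H(x,p,\g,\mu):=\inf_{a\in A}h(x,p,\g,\mu,a),\qquad h:=b\cdot p+\tfrac12\si^1(\si^1)^\top:\g+f,\qquad a^0:=\tfrac12\si^0(\si^0)^\top.
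\]
The master equation is
\begin{equation}\label{master}
\pa_tV+H(x,\pa_xV,\pa_{xx}V,\mu)+a^0(x):\pa_{xx}V+\mathbb MV=0,\qquad V(T,\cdot)=g,
\end{equation}
where, with $(\bar b,\bar a)(t,x,\mu):=(\pa_pH,\pa_\g H)\big(x,\pa_xV(t,x,\mu),\pa_{xx}V(t,x,\mu),\mu\big)$,
\begin{align*}
\mathbb MV:=\iint\Big[&\pa_\mu V(t,x,\mu,\tilde x)\cdot\bar b(t,\tilde x,\mu)+\pa_{\tilde x\mu}V(t,x,\mu,\tilde x):\big(\bar a(t,\tilde x,\mu)+a^0(\tilde x)\big)\\
&+\pa_{x\mu}V(t,x,\mu,\tilde x):\si^0(x)\si^0(\tilde x)^\top\\
&+\tfrac12\pa_{\mu\mu}V(t,x,\mu,\tilde x,\bar x):\si^0(\tilde x)\si^0(\bar x)^\top\Big]\mu(d\tilde x)\mu(d\bar x).
\end{align*}
A solution is \emph{classical} if $V,\pa_xV,\pa_{xx}V$ are continuously differentiable in $t$ and have bounded continuous first and second order derivatives in $(x,\mu)$. It is \emph{smooth} if $V\in\cC^\infty_b$.

\begin{assum}\label{assum-data}
(i) $g\in\cC_b^\infty$, and $\si^0$ is bounded with bounded derivatives of all orders.

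(ii) $b,\si^1,f$ are continuous, and twice differentiable in $x$ with first and second $x$-derivatives bounded uniformly in $(x,a,\mu)$. The matrix $\si^1$ is symmetric positive definite, and $\lambda I\le\frac12(\si^1)^2\le\Lambda I$ for some $0<\lambda\le\Lambda$.

(iii) The infimum in $H$ is attained at a Borel function $\phi(x,p,\g,\mu)$. The function $H$ is smooth, and for every $R$ each of its derivatives of order at least one is bounded on $\{|p|,|\g|\le R\}$.

(iv) For every $R$ there is $L(R)$ such that, whenever $|p|\le R$,
\[
|\pa_pH|+|\pa_{p\mu}H|+|\pa_{\g\mu}H|\le L(R),\qquad |\pa_\mu H|+|\pa_{x\mu}H|+|\pa_{\tilde x\mu}H|+|\pa_{\mu\mu}H|\le L(R)(1+|\g|).
\]
\end{assum}

Write $\theta=(x,p,\g)$. For $a=\phi(\theta,\mu)$, the nonnegative function $h(\cdot,\mu,a)-H(\cdot,\mu)$ vanishes at $\theta$. So at that point $\pa_\theta H=\pa_\theta h$ and $\pa_\theta^2H\le\pa_\theta^2h$. In particular $b=\pa_pH$ and $\si^1=(2\pa_\g H)^{1/2}$ at the minimizer. Moreover, for some constant $L$ and all $\zeta=(e,q,Q)\in\R^d\times\R^d\times\dbS^d$,
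\begin{equation}\label{structure}
\begin{gathered}
\lambda I\le\pa_\g H\le\Lambda I,\qquad |\pa_xH|\le L(1+|p|+|\g|),\\
\pa^2_\theta H[\zeta,\zeta]\le L|e|\big((1+|p|+|\g|)|e|+|q|+|Q|\big).
\end{gathered}
\end{equation}
We also have, whenever $|p|,|\g|,|b(x,a,\mu)|\le R$,
\begin{equation}\label{gap}
h(\theta,\mu,a)-H(\theta,\mu)\ge c_R\Big(|b-\pa_pH|^2+\big|\tfrac12(\si^1)^2-\pa_\g H\big|^2\Big).
\end{equation}
Indeed, as a function of $(p,\g)$, $\psi:=h-H$ is nonnegative with locally bounded Hessian, and the bracket is $|\pa\psi|^2$. Moving by $-s\,\pa\psi$ with $s=s(R)$ small gives $0\le\psi-\frac s2|\pa\psi|^2$.

\begin{assum}\label{assum-mon}
One of the following two conditions holds.

\smallskip\noindent
{\rm(LL)} $b$ and $\si^1$ do not depend on $\mu$, $f=f_0(x,a)+f_1(x,\mu)$, and for $U=f_1,g$,
\[
\int\big[U(x,\mu^1)-U(x,\mu^2)\big](\mu^1-\mu^2)(dx)\ge0\qquad\text{for all }\mu^1,\mu^2\in\cP_2.
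\]
{\rm(D)} $\si^0$ is constant, $A\subset\R^d\times\dbS^d$ is open, and $(b,\si^1)(x,a,\mu)=a$. The cost $f$ is differentiable in $a$, and $\pa_xf$ is Lipschitz continuous in $(x,a,\mu)$ under $W_2$. For some $c_0>0$,
\[
\E[\D\pa_xg\cdot\D\xi]\ge0,\qquad \E[\D\pa_xf\cdot\D\xi+\D\pa_af\cdot\D\a]\ge c_0\E|\D\a|^2.
\]
Here $\D$ denotes the difference of the values at $(\xi^i,\a^i,\cL_{\xi^i})$, $i=1,2$, for any random variables such that all the factors are square integrable.
\end{assum}

Condition (D) is the first order condition used in \cite{JT} for affine dynamics. Our main result is the following.

\begin{thm}\label{thm-main}
Let Assumptions \ref{assum-data} and \ref{assum-mon} hold. For every $d\ge1$ and $T>0$, the master equation \eqref{master} has a unique classical solution $V$ on $[0,T]$, and $V\in\cC_b^\infty$. At every $(t,\xi)$ there is an MFE, its flow and state process are unique, and its cost is $\E[V(t,\xi,\cL_\xi)]$.
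\end{thm}

\begin{eg}
Let the control be $a=(b,\si^1)$, with $b\in\R^d$ and $\sqrt2I<\si^1<2I$. Put $P:=\frac12(\si^1)^2-I$ and
\[
f:=\tfrac12|b|^2+\tr\big[P\log P+(I-P)\log(I-P)\big]+f_1(x,\mu).
\]
Then $H=-\frac12|p|^2+\tr\g-\log\det(I+e^{-\g})+f_1$, and Assumption \ref{assum-data} holds for $f_1,g\in\cC_b^\infty$ and $\si^0$ as in (i). Take $f_1=g=k*\mu$. If $k$ is a Gaussian kernel, (LL) holds. If $k(x)=\sqrt{1+|x|^2}$ and $\si^0$ is constant, (D) holds, because $k$ is even and convex and the trace term equals $\tr\varphi(\si^1)$ for a function with $\varphi''\ge1$.
\end{eg}

For a classical solution $V$, put $\bar\si:=(2\bar a)^{1/2}$. The McKean-Vlasov SDE
\begin{equation}\label{MKV}
dX_s=\bar b(s,X_s,m_s)ds+\bar\si(s,X_s,m_s)dB^1_s+\si^0(X_s)dB^0_s,\quad X_t=\xi,\quad m_s=\cL_{X_s|\cF^0_s},
\end{equation}
has bounded Lipschitz coefficients. We denote its flow by $m^{t,\mu}$, where $\mu=\cL_\xi$. A smooth solution on $(t_*,T]$ means a smooth solution on $[t_0,T]$ for each $t_0>t_*$.

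\begin{thm}\label{thm-criterion}
Let Assumption \ref{assum-data} hold, $0\le t_*<T$, and let $V$ be a smooth solution on $(t_*,T]$.

(i) $\pa_xV$ and $\pa_{xx}V$ are bounded on $(t_*,T]\times\R^d\times\cP_2$.

(ii) If $|V(t,x,\mu^1)-V(t,x,\mu^2)|\le\varpi(W_2(\mu^1,\mu^2))$ on this set for a modulus $\varpi$, then $\pa^n_xV$ is bounded on it for every $n\ge1$.

(iii) $V$ extends to a smooth solution on $[t_*-\e,T]$ for some $\e>0$ if and only if, for some $M$,
\begin{equation}\label{stable}
\E\big[W_2^2(m_s^{t,\mu^1},m_s^{t,\mu^2})\big]\le MW_2^2(\mu^1,\mu^2)\qquad\text{for all }t_*<t\le s\le T,\ \mu^1,\mu^2\in\cP_2.
\end{equation}
\end{thm}

The data do not depend on time, so negative times cause no problem in (iii).

\subsection{Local existence and verification}

We use the following consequence of \cite[Theorem 7.2]{MZZlocal}. Assumption \ref{assum-data} implies the hypotheses of that theorem for every order of smoothness, and its time step does not depend on that order.

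\begin{thm}[Mou-Zhang-Zhou]\label{thm-local}
Let Assumption \ref{assum-data} hold, with $|\pa_x^{j+1}g|,|\pa^j_x\pa_\mu g|\le L_g$ for $j=0,1,2$. There is $\e_0>0$, depending on $g$ only through $L_g$, such that \eqref{master} has a smooth solution on $[T-\e_0,T]$.
\end{thm}

\begin{prop}\label{prop-verify}
Let Assumption \ref{assum-data} hold and let $V$ be a classical solution on $[t,T]$. Then \eqref{MKV}, with the feedback control $\phi(x,\pa_xV,\pa_{xx}V,m_s)$, is an MFE with cost $\E[V(t,\xi,\cL_\xi)]$. Every MFE solves \eqref{MKV}. There is no other classical solution on $[t,T]$.
\end{prop}

\begin{proof}
Let $(X,\a)$ be admissible for a flow $m$ with $m_s=\cL_{X_s|\cF_s^0}$ and $m_t=\mu$. Define
\begin{align*}
\D_s=(\D^b_s,\D^a_s)&:=\big(b,\tfrac12(\si^1)^2\big)(X_s,\a_s,m_s)-(\bar b,\bar a)(s,X_s,m_s),\\
\cR_s(x)&:=\E\big[\pa_\mu V(s,x,m_s,X_s)\cdot\D_s^b+\pa_{\tilde x\mu}V(s,x,m_s,X_s):\D^a_s\,\big|\,\cF^0_s\big].
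\end{align*}
For any pair $(X',\a')$ admissible for $m$, the It\^o formula and \eqref{master} give
\begin{equation}\label{verify}
J(m;X',\a')=\E\Big[V(t,X'_t,\mu)+\int_t^T\big(\Psi_s(X'_s,\a'_s)+\cR_s(X'_s)\big)ds\Big],
\end{equation}
where $\Psi_s(x,a)\ge0$ is $h(\cdot,a)-H$ evaluated at $(x,\pa_xV(s,x,m_s),\pa_{xx}V(s,x,m_s),m_s)$. For \eqref{MKV} we have $\cR=0$, and $\Psi=0$ along the feedback control. So it is an MFE, and $V(t,x,\mu)$ is the optimal cost from $x$ against $m^{t,\mu}$.

Conversely, let $(m,X,\a)$ be an MFE. Suppose that $\D=0$ a.e.\ on $[r',T]$, which is trivially true for $r'=T$, and let $r<r'$. Let $(X',\a')$ agree with $(X,\a)$ until $r$ and follow the feedback control afterwards. Put $\mathcal I:=\E\int_r^{r'}|\D_s|^2ds$. Then $\E|X_s-X'_s|^2\le C\mathcal I$, and $|\pa_x\cR_s|\le C\E[|\D_s|\,|\cF^0_s]$. Optimality, \eqref{verify} and \eqref{gap} yield
\[
c\,\mathcal I\le\E\int_r^{r'}[\cR_s(X_s')-\cR_s(X_s)]ds\le C\sqrt{r'-r}\;\mathcal I .
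\]
The constants do not depend on $r,r'$. After finitely many steps we get $\D=0$ on $[t,T]$, so $X$ solves \eqref{MKV}. Two classical solutions therefore generate the same flows, and hence the same optimal costs.
\end{proof}

\section{An Evans-Krylov estimate for backward SPDEs}\label{sect-EK}

Let $\si^0$ be as in Assumption \ref{assum-data} and $0\le t_0<T$. Consider on $[t_0,T]\times\R^d$ the equation
\begin{equation}\label{BSPDE}
du_t=-\big[\cH_t(x,\pa_xu_t,\pa_{xx}u_t)+F_t(x)+\cA(u_t,v_t)\big]dt+v_t\cdot dB^0_t,\qquad u_T=G,
\end{equation}
where $\cA(u,v):=a^0:\pa_{xx}u+\sum_k\si^0_k\cdot\pa_xv^k$. All fields are $\dbF^0$-progressively measurable, and $G$ is $\cF^0_T$-measurable. Here $(u,v)$ is called a \emph{smooth solution} if both fields are smooth in $x$, $u$ and its derivatives are continuous in $t$, $\E\sup_t|u_t(0)|^2<\infty$, and $\pa_x^{n+1}u,\pa_x^nv$ are bounded for every $n\ge0$. These bounds only justify the computations and never enter the constants.

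\begin{assum}\label{assum-BSPDE}
(i) $\cH$ is continuous in $t$, smooth in $\theta=(x,p,\g)$, satisfies \eqref{structure}, and $\cH_t(x,0,0)=0$. For every $R$, $\pa_p\cH$ is bounded on $\{|p|\le R\}$ and each $\pa_\theta^n\cH$ is bounded on $\{|p|,|\g|\le R\}$.

(ii) $\pa_x^nF$ and $\pa_x^nG$ are bounded for every $n\ge1$.

(iii) $d\cH_t=\cH'_tdt+\cH''_t\cdot dB^0_t$, with $\cH'$ and $\cH''$ continuously differentiable in $\theta$, and for $|p|\le R$,
\[
|\cH'|+|\cH''|+|\pa_x\cH''|\le L(R)(1+|\g|),\qquad|\pa_p\cH''|+|\pa_\g\cH''|\le L(R).
\]
\end{assum}

In this section ``the data'' means $d,T,\si^0$ and the bounds in this assumption.

\begin{thm}\label{thm-EK}
Let Assumption \ref{assum-BSPDE} hold and let $(u,v)$ be a smooth solution of \eqref{BSPDE}.

(i) $|\pa_xu|+|\pa_{xx}u|\le C$, where $C$ depends only on the data. The bound on $\pa_xu$ does not use Assumption \ref{assum-BSPDE} (iii).

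(ii) Suppose that, for a modulus $\varpi$,
\begin{equation}\label{continuity}
\E_t\big|u_s(x)-\E_t[u_s(x)]\big|\le\varpi(s-t)\qquad\text{for all }t_0\le t\le s\le T,\ x\in\R^d.
\end{equation}
Then $|\pa_x^nu|\le C_n$ for every $n\ge1$, where $C_n$ depends only on $n$, $\varpi$ and the data.
\end{thm}

We begin with the processes used in the proof. Set $\Theta_t(x):=(x,\pa_xu_t(x),\pa_{xx}u_t(x))$ and
\[
\bar b_t:=\pa_p\cH_t(\Theta_t),\qquad\bar a_t:=\pa_\g\cH_t(\Theta_t),\qquad\bar\si_t:=(2\bar a_t)^{1/2}.
\]
Let $X$ solve, from an arbitrary point at an arbitrary initial time,
\begin{equation}\label{X}
dX_t=\bar b_t(X_t)dt+\bar\si_t(X_t)dB^1_t+\si^0(X_t)dB^0_t.
\end{equation}
All estimates will be uniform in the starting time and point. Hence a bound on $Y^n_t:=\pa_x^nu_t(X_t)$ is a bound on $\pa^n_xu$. Differentiating \eqref{BSPDE} and applying the It\^o-Wentzell formula, we get for $n\ge1$
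\begin{equation}\label{Yn}
dY^n_t=-\beta^n_tdt+Z^n_tdB_t,\qquad Z^{n,0}=\pa_x^{n+1}u\,\si^0+\pa_x^nv,\qquad Z^{n,1}=\pa_x^{n+1}u\,\bar\si,
\end{equation}
where $Z^n=(Z^{n,0},Z^{n,1})$, all fields are evaluated at $(t,X_t)$, and
\begin{align*}
\beta^n&=\pa_x^n[\cH(\Theta)]-\bar b\cdot\pa_x(\pa_x^nu)-\bar a:\pa_{xx}(\pa^n_xu)+R^n,\\
R^n&:=\pa_x^nF+\pa_x^n\cA(u,v)-\cA(\pa^n_xu,\pa^n_xv).
\end{align*}
Since $\bar a\ge\lambda I$ and $\si^0$ is bounded, we have
\begin{equation}\label{Zcontrols}
|Y^{n+1}|+|\pa_x^nv|\le C|Z^n|,\qquad\text{and hence}\qquad|R^n|\le C\Big(1+\sum_{j=1}^n|Z^j|\Big).
\end{equation}

\begin{proof}[\bf Proof of Theorem \ref{thm-EK} (i)]
We proceed in three steps.

\step1 We have $\beta^1=\pa_x\cH+R^1$. By \eqref{structure} and \eqref{Zcontrols}, $|\beta^1|\le C(1+|Y^1|+|Z^1|)$. The It\^o formula for $|Y^1|^2$ and Gronwall's inequality give
\begin{equation}\label{gradient}
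|Y^1_t|^2+\E_t\int_t^T|Z^1_s|^2ds\le C.
\end{equation}
Thus $\pa_xu$ and $\bar b$ are bounded.

\step2 Let $\kappa:=C(1+|Z^1|+|Z^2|)$, with $C$ large, and $\Phi_t:=\cH_t(X_t,Y_t^1,Y^2_t)$. We claim that for $t\le s$,
\begin{equation}\label{subsuper}
\beta^2\le\kappa I,\qquad Y_t^2\le\E_t\Big[Y^2_s+\int_t^s\kappa_rdr\,I\Big],\qquad\Phi_t\ge\E_t\Big[\Phi_s-\int_t^s\kappa_rdr\Big].
\end{equation}
For $e\in\R^d$, with $\pa_e$ the derivative in the direction $e$,
\begin{equation}\label{beta2}
e^\top\beta^2e=\pa_\theta^2\cH[\pa_e\Theta,\pa_e\Theta]+e^\top R^2e.
\end{equation}
So the first two inequalities follow from \eqref{structure}, \eqref{Zcontrols} and \eqref{gradient}.

Next, the coefficient of $dB^{1,k}$ in $d(X,Y^1,Y^2)$ is $\pa_{\bar\si_k}\Theta$. Let $\zeta_k$ be the coefficient of $dB^{0,k}$; its first component is $\si^0_k$. By the It\^o-Wentzell formula, the drift of $\Phi$ is
\[
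\pa_x\cH\cdot\bar b-\bar b\cdot\beta^1-\bar a:\beta^2+\frac12\sum_k\pa_\theta^2\cH[\pa_{\bar\si_k}\Theta,\pa_{\bar\si_k}\Theta]+\frac12\sum_k\pa_\theta^2\cH[\zeta_k,\zeta_k]+\cH'+\sum_k\pa_\theta(\cH'')^k\cdot\zeta_k .
\]
Since $\bar a=\frac12\sum_k\bar\si_k\bar\si_k^\top$, \eqref{beta2} shows that the first four terms add up to $-\bar b\cdot R^1-\bar a:R^2$. The others are at most $C(1+|Z^1|+|Z^2|)$, by \eqref{structure} and Assumption \ref{assum-BSPDE} (iii). This proves \eqref{subsuper}.

\step3 Fix $t_1<t_2$. Let $N$ be the essential supremum of $|\pa_{xx}u|$ over the times in $[t_1,t_2]$, and $N'$ the one at time $t_2$. Since $0\le Y^2+NI\le2NI$ and $\beta^2\le\kappa I$, the It\^o formula gives, for $t_1\le t\le s\le t_2$,
\begin{equation}\label{energy}
\E_t\int_t^s|Z_r^2|^2dr\le\E_t\Big[|Y_s^2+NI|^2-|Y_t^2+NI|^2+4dN\int_t^s\kappa_rdr\Big].
\end{equation}
By Young's inequality and \eqref{gradient}, the left side is at most $C(1+N^2)$. Therefore
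\[
\E_t\int_t^s\kappa_rdr\le C(1+N)\sqrt{s-t}.
\]
By ellipticity, $\lambda\tr(Y^2_t)^-\le C+\Lambda\tr(Y_t^2)^+-\Phi_t$, and $|\Phi_{t_2}|\le C(1+N')$. Now \eqref{subsuper} with $s=t_2$ bounds first $(Y_t^2)^+$ and then $(Y^2_t)^-$, and we obtain
\[
N\le C(1+N')+C(1+N)\sqrt{t_2-t_1}.
\]
Hence $N\le C(1+N')$ whenever $t_2-t_1$ is below a constant determined by the data. Iterating backward from $T$ completes the proof.
\end{proof}

From now on $N$ is the global bound on $|\pa_{xx}u|$. The above proof also gives
\begin{equation}\label{BMO}
\cE_{t,s}:=\E_t\int_t^s\big(|Z_r^1|^2+|Z_r^2|^2\big)dr\le C,\qquad\E_t\Big[|X_s-X_t|+\int_t^s(\kappa_r+|\beta^1_r|)dr\Big]\le C\sqrt{s-t}.
\end{equation}
Starting $X$ from $y$ at time $t$ and using that $\pa_xu$ is Lipschitz continuous, we deduce
\begin{equation}\label{mean}
\big|\pa_xu_t(y)-\E_t[\pa_xu_s(y)]\big|\le C\sqrt{s-t},\qquad y\in\R^d.
\end{equation}

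The next lemma is the key point. It does not use \eqref{continuity}.

\begin{lem}\label{lem-flat}
For each $K\ge1$ there is $C_K$ such that, for $0<\rho\le1$ and $t+\rho^2\le T$,
\[
\big|Y^2_t-\nabla_{K\rho}\pa_xu_t(X_t)\big|\le\frac CK+C_K\big(\rho+\cE_{t,t+\rho^2}\big)^{1/4},
\]
where $C$ does not depend on $K$.
\end{lem}

\begin{proof}
Write $s:=t+\rho^2$, $\d:=(\rho+\cE_{t,s})^{1/2}\le C$, $S:=\bar\si_t(X_t)$ and $\D B^i:=B^i_s-B^i_t$.

\step1 We freeze the coefficients. By \eqref{beta2} and part (i), $|\beta^2|\le C(1+|Z^1|^2+|Z^2|^2)$. Hence, for $r\in[t,s]$,
\[
\E_t\int_t^s|\beta^1_{r'}|dr'\le C\rho\d,\qquad\E_t\big[|X_r-X_t|+|Y^1_r-Y^1_t|+|Y^2_r-Y^2_t|\big]\le C\d.
\]
For bounded $(p,\g)$, Assumption \ref{assum-BSPDE} (iii) gives $\E_t|\cH_r(\theta)-\cH_t(\theta)|\le C\rho$. Comparing $\pa_\g\cH$ with difference quotients of step $\sqrt\rho$, we get $\E_t|\pa_\g\cH_r(\theta)-\pa_\g\cH_t(\theta)|\le C\sqrt\rho\le C\d$. The processes $\bar\si(X)$, $\si^0(X)$ and $Z^{1,1}=Y^2\bar\si(X)$ are bounded by $C$, so
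\[
\E_t\big[|\bar\si_r(X_r)-S|^2+|\si^0(X_r)-\si^0(X_t)|^2+|Z^{1,1}_r-Y^2_tS|^2\big]\le C\d .
\]
Thus $X_s$ differs from $X_t+S\D B^1+\si^0(X_t)\D B^0$ by at most $C\rho\sqrt\d$ in conditional mean. Insert this in \eqref{Yn} with $n=1$. Since $\pa_xu_s$ is Lipschitz continuous,
\begin{equation}\label{frozen}
\E_t\Big|\pa_xu_s\big(X_t+S\D B^1+\si^0(X_t)\D B^0\big)-Y^1_t-Y^2_tS\D B^1-\int_t^sZ_r^{1,0}dB^0_r\Big|\le C\rho\sqrt\d .
\end{equation}

\step2 We average out the common noise by conditioning on $\cF_t\vee\cF^1_T$. The stochastic integral in \eqref{frozen} has conditional mean zero, because $B^0$ is a Brownian motion for the filtration $(\cF_r\vee\cF_T^1)_r$. Since $u_s$ is $\cF^0_s$-measurable, the conditional mean of the first term is $q(S\D B^1)$, where
\[
q(y):=\E_t\big[\pa_xu_s\big(X_t+y+\si^0(X_t)\D B^0\big)\big].
\]
Define the $\cF_t$-measurable, $C$-Lipschitz function
\[
\psi(y):=\rho^{-1}\big|q(\rho y)-Y^1_t-\rho Y^2_ty\big|.
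\]
By \eqref{frozen} and Jensen's inequality, the integral of $\psi$ against the centered Gaussian law with covariance $S^2$ is at most $C\sqrt\d$. As $2\lambda I\le S^2\le2\Lambda I$, the density of this law is at least $c_K>0$ on the ball of radius $K+1$. Comparing $\psi(y)$ with its average over the unit ball around $y$, we find
\[
\psi(y)\le C+C_K\sqrt\d\qquad\text{for }|y|\le K.
\]
Finally, $|q(y)-\pa_xu_t(X_t+y)|\le C\rho$ for all $y$, by \eqref{mean}. Therefore, for $|y|\le K$,
\[
\big|\pa_xu_t(X_t+\rho y)-\pa_xu_t(X_t)-\rho Y^2_ty\big|\le\rho\big(C+C_K\sqrt\d\big).
\]
Take $y=Ke_i$ and divide by $K\rho$.
\end{proof}

The second lemma goes in the opposite direction: it bounds the quadratic variation \emph{before} a time at which the Hessian is close to a difference quotient. Put $\varpi_1(\tau):=\sqrt\tau+\sqrt{\varpi(\tau)}$.

\begin{lem}\label{lem-energy}
Assume \eqref{continuity}. For all $t\le s\le T$ and $l>0$,
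\[
\E_t\int_t^s|Z^2_r|^2dr\le C\,\E_t\big|Y^2_s-\nabla_l\pa_xu_s(X_s)\big|+C(1+l^{-1})\varpi_1(s-t).
\]
\end{lem}

\begin{proof}
We have $|\pa_xu-\nabla_ru|\le Cr$. So \eqref{continuity} gives $\E_t|\pa_xu_s(y)-\E_t\pa_xu_s(y)|\le Cr+C\varpi(s-t)/r$ for every $r>0$. Optimizing in $r$ and using \eqref{BMO} and \eqref{mean}, we get
\begin{equation}\label{Ducont}
\E_t\big|\pa_xu_s(X_s+y)-\pa_xu_t(X_t+y)\big|\le C\varpi_1(s-t),\qquad y\in\R^d.
\end{equation}
Let $\bar Y:=\E_t[Y_s^2]$ and $\eta:=\E_t|Y^2_s-\bar Y|+\varpi_1(s-t)$. For any $\cF_t$-measurable matrix $\Gamma$ we have $\E_t|Y^2_s-\bar Y|\le2\E_t|Y_s^2-\Gamma|$. Taking $\Gamma=\nabla_l\pa_xu_t(X_t)$ and using \eqref{Ducont}, we see that it suffices to bound the left side of the lemma by $C\eta$.

By \eqref{subsuper} and \eqref{BMO}, $Q:=\bar Y+C\sqrt{s-t}\,I-Y^2_t\ge0$. By the same estimates, \eqref{Ducont} with $y=0$, and Assumption \ref{assum-BSPDE} (iii),
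\[
\Phi_t\ge\E_t\big[\cH_s(X_t,Y_t^1,\bar Y)\big]-C\eta\ge\cH_t(X_t,Y^1_t,\bar Y)-C\eta.
\]
Ellipticity now gives
\[
\lambda\tr Q\le\cH_t(X_t,Y^1_t,Y_t^2+Q)-\Phi_t\le C\eta .
\]
Hence $|Y^2_t-\bar Y|\le C\eta$, and so $\E_t|Y_s^2-Y^2_t|\le C\eta$. The claim follows from \eqref{energy}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-EK} (ii)]
We proceed in two steps.

\step1 We show that for every $\e\in(0,1)$ there is $\tau>0$, depending only on $\e$, $\varpi$ and the data, such that
\begin{equation}\label{slice}
\E_t\int_t^{(t+\tau)\wedge T}|Z_r^2|^2dr\le C\e\qquad\text{for all }t,
\end{equation}
with $C$ independent of $\e$. Let $K:=1/\e$ and choose an integer $k$ with $C_Kk^{-1/4}\le\e$. Then choose successively $1\ge\tau_0>\tau_1>\dots>\tau_k=:\tau>0$ such that
\[
C_K\tau_0^{1/4}\le\e,\qquad\varpi_1(\tau_0)\le\e^2,\qquad\tau_{j+1}\le\tau_j/2,\qquad\varpi_1(\tau_{j+1})\le\sqrt{\tau_j}.
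\]
If $t+\tau_0>T$, then \eqref{slice} follows from Lemma \ref{lem-energy} with $s=T$ and $l=\e$, since $\pa_x^3G$ is bounded.

Otherwise, for $0\le j<k$ put
\[
\rho_j:=\sqrt{\tau_j-\tau_{j+1}}\ge\sqrt{\tau_j/2},\qquad E_j:=\E_t\int_{t+\tau_{j+1}}^{t+\tau_j}\big(|Z^1_r|^2+|Z_r^2|^2\big)dr.
\]
Apply Lemma \ref{lem-energy} with $s=t+\tau_{j+1}$ and $l=K\rho_j$, and note that $(1+l^{-1})\varpi_1(\tau_{j+1})\le3\e$. Then apply Lemma \ref{lem-flat} at time $s$ with $\rho=\rho_j$. By Jensen's inequality,
\[
\E_t\int_t^{t+\tau}|Z^2_r|^2dr\le\E_t\int_t^{t+\tau_{j+1}}|Z^2_r|^2dr\le C\e+CC_KE_j^{1/4}.
\]
This holds a.s.\ for every $j$. The intervals defining the $E_j$ do not overlap, so $\min_jE_j\le C/k$ by \eqref{BMO}. This proves \eqref{slice}.

\step2 We show by induction that $|Y_t^n|^2+\E_t\int_t^T|Z_r^n|^2dr\le C_n$. This is known for $n=1,2$. Let $n\ge3$, assume it for lower orders, and put $\chi:=1+|Y^3|^2+\sum_{j<n}|Z^j|$. Since $|Y^3|\le C|Z^2|$, \eqref{slice} and the induction hypothesis show that $\E_t\int_t^s\chi_rdr\to0$ uniformly as $s-t\to0$. We claim that
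\begin{equation}\label{betan}
|\beta^n|\le C\sqrt\chi\,|Z^n|+C\chi(1+|Y^n|).
\end{equation}
The term $R^n$ satisfies this bound by \eqref{Zcontrols}. By the chain rule, $\beta^n-R^n$ is a sum of terms $\pa_\theta^i\cH[\pa_x^{j_1}\Theta,\dots,\pa_x^{j_i}\Theta]$, with $i\ge2$ and positive $j_1,\dots,j_i$ adding up to $n$. For $j\ge1$, $|\pa_x^j\Theta|$ is at most $C$ if $j\le n-3$, at most $C(1+|Y^n|)$ if $j=n-2$, and at most $C(1+|Y^n|+|Z^n|)$ if $j=n-1$. So each term is bounded by $C(1+|Y^n|)$, with three exceptions:
\begin{itemize}
\item the indices $(n-1,1)$ give $C(1+|Y^n|+|Z^n|)(1+|Y^3|)$;
\item for $n=3$, the indices $(1,1,1)$ give $C(1+|Y^3|)^3$;
\item for $n=4$, the indices $(2,2)$ give $C(1+|Y^4|)^2\le C(1+|Z^3|)(1+|Y^4|)$.
\end{itemize}
All three satisfy \eqref{betan}.

Let $M$ and $M'$ be the essential suprema of $|\pa_x^nu|$ on $[t_1,t_2]$ and at $t_2$. By the It\^o formula, \eqref{betan} and Young's inequality, for $t\in[t_1,t_2]$,
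\[
|Y^n_t|^2+\frac12\E_t\int_t^{t_2}|Z^n_r|^2dr\le(M')^2+C(1+M^2)\,\E_t\int_t^{t_2}\chi_rdr .
\]
If $t_2-t_1$ is below a constant depending only on $n$, $\varpi$ and the data, the last term is at most $\frac12(1+M^2)$. Then $M^2\le2(M')^2+1$, and the integral of $|Z^n|^2$ is bounded as well. Iterating backward from $T$ closes the induction.
\end{proof}

\begin{rem}
For a deterministic equation, \eqref{continuity} holds with $\varpi=0$. The proof then gives the classical a priori estimate without any Harnack inequality. Unlike in \cite{Evans,Krylov}, however, the constants depend on the higher derivatives of $\cH$.
\end{rem}

We shall also need a standard stability estimate.

\begin{lem}\label{lem-stability}
For $i=1,2$, let $(u^i,v^i)$ be smooth solutions with coefficients $(\cH^i,F^i,G^i)$ satisfying Assumption \ref{assum-BSPDE}. Put $z:=u^1-u^2$ and $w:=(\cH^1-\cH^2)(\Theta^2)+F^1-F^2$. For $t\le s$,
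\[
\|z_t\|_0\le\E_t\Big[\|z_s\|_0+\int_t^s\|w_r\|_0dr\Big],\qquad\|z_t\|^2_2\le C\,\E_t\Big[\|z_s\|^2_2+\int_t^s\|w_r\|_2^2dr\Big],
\]
where $C$ depends only on the data and on bounds for $\pa^n_xu^i$, $1\le n\le4$.
\end{lem}

\begin{proof}
Let $(\check b,\check a):=\int_0^1(\pa_p\cH^1,\pa_\g\cH^1)(\Theta^2+r(\Theta^1-\Theta^2))dr$. Then
\[
dz=-\big[\check b\cdot\pa_xz+\check a:\pa_{xx}z+w+\cA(z,v^1-v^2)\big]dt+(v^1-v^2)\cdot dB^0.
\]
Let $\check X$ solve \eqref{X} with $(\check b,\check a)$ in place of $(\bar b,\bar a)$. The drift of $z(\check X)$ is $-w(\check X)$, which gives the first estimate. For the second, note that $\check b$ and $\check a$ have two bounded derivatives. As in \eqref{Yn} and \eqref{Zcontrols}, the vector $(z,\pa_xz,\pa_{xx}z)(\check X)$ has a martingale integrand $Z$ and a drift bounded by $C(|Z|+\|w\|_2)$. Apply the It\^o formula to its squared norm and use Gronwall's inequality.
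\end{proof}

\section{The continuation criterion}\label{sect-criterion}

Let $V$ be a smooth solution on $(t_*,T]$. In this section and the next, constants do not depend on the initial time $t>t_*$ or on the initial laws. For $m=m^{t,\mu}$, set
\begin{gather*}
u_s(x):=V(s,x,m_s),\qquad v_s(x):=\int\si^0(\tilde x)^\top\pa_\mu V(s,x,m_s,\tilde x)m_s(d\tilde x),\\
F_s(x):=H(x,0,0,m_s),\qquad\cH_s(\theta):=H(\theta,m_s)-F_s(x),\qquad G(x):=g(x,m_T).
\end{gather*}
By the It\^o formula and \eqref{master}, $(u,v)$ is a smooth solution of \eqref{BSPDE} on $[t,T]$. The coefficients in \eqref{X} are $\bar b(s,\cdot,m_s)$ and $\bar\si(s,\cdot,m_s)$. Given two initial conditions $\xi^i$ with laws $\mu^i$, we write $X^i,m^i,u^i,\bar b^i,\bar\si^i$ for the objects generated by \eqref{MKV}, and $z:=u^1-u^2$. Note that $z_t=V(t,\cdot,\mu^1)-V(t,\cdot,\mu^2)$.

\begin{proof}[\bf Proof of Theorem \ref{thm-criterion}]
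We proceed in three steps.

\step1 Assumption \ref{assum-BSPDE} (i) and (ii) hold with uniform constants. So $\pa_xV$, and hence $\bar b$, is bounded. All coefficients of \eqref{MKV} are now uniformly bounded. The It\^o formula for $H(\theta,m_s)$ and Assumption \ref{assum-data} (iv) then give Assumption \ref{assum-BSPDE} (iii) with uniform constants. Theorem \ref{thm-EK} (i) proves (i).

Under the hypothesis of (ii), for $t\le r\le s$ we have $\E_rW_2(m_s,m_r)\le C\sqrt{s-r}$, and so
\[
\E_r|u_s(x)-\E_ru_s(x)|\le2\,\E_r|V(s,x,m_s)-V(s,x,m_r)|\le2\varpi(C\sqrt{s-r}).
\]
Theorem \ref{thm-EK} (ii) proves (ii).

We record two consequences of Lemma \ref{lem-stability}. By (i) alone,
\begin{equation}\label{z0}
\|z_t\|_0\le C\sup_{t\le s\le T}\E\,W_1(m_s^1,m_s^2).
\end{equation}
Whenever the conclusion of (ii) holds, $\bar b$ and $\bar\si$ are uniformly Lipschitz continuous in $x$, and
\begin{equation}\label{z2}
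\|z_s\|_2^2\le C\,\E_s\Big[\|z_{s'}\|_2^2+\int_s^{s'}W_1^2(m_r^1,m_r^2)dr\Big]\quad(s\le s'),\qquad\|z_T\|_2\le CW_1(m^1_T,m^2_T).
\end{equation}

\step2 Assume \eqref{stable}. By \eqref{z0}, (ii) applies. Then \eqref{z2} gives
\begin{equation}\label{W2Lip}
\|V(t,\cdot,\mu^1)-V(t,\cdot,\mu^2)\|_2\le CW_2(\mu^1,\mu^2).
\end{equation}
Let $\ell(t)$ be the best constant in this inequality with $W_1$ in place of $W_2$. It is finite for $t>t_*$, and we show that it is bounded.

Fix $t<t'\le T$ and choose $\xi^1,\xi^2$ with $\E|\xi^1-\xi^2|=W_1(\mu^1,\mu^2)=:\d$. Let $X^x$ and $\hat X$ solve \eqref{X} with coefficients $(\bar b^1,\bar\si^1)$, from $x$ and from $\xi^2$ at time $t$. Put $\hat m_s:=\cL_{\hat X_s|\cF^0_s}$. Then
\[
W_1(m_s^1,\hat m_s)\le\int\E\big[|X_s^x-X_s^{x'}|\,\big|\,\cF^0_s\big]\,\cL_{(\xi^1,\xi^2)}(dx,dx'),
\]
and Minkowski's inequality gives $\E W_1^2(m_s^1,\hat m_s)\le C\d^2$. Let $D:=\sup_{t\le s\le t'}\E|\hat X_s-X^2_s|^2$. Then $\E W_1^2(m^1_s,m^2_s)\le C(\d^2+D)$ on $[t,t']$, and by \eqref{W2Lip},
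\[
\|z_{t'}\|_2\le\ell(t')W_1(m_{t'}^1,\hat m_{t'})+CW_2(\hat m_{t'},m_{t'}^2).
\]
So \eqref{z2} yields
\begin{equation}\label{zs}
\E\|z_s\|_2^2\le C\big(1+\ell(t')^2\big)\d^2+CD,\qquad t\le s\le t'.
\end{equation}
Since $|\bar b_s^1-\bar b^2_s|+|\bar\si_s^1-\bar\si_s^2|\le C\|z_s\|_2+CW_1(m^1_s,m^2_s)$, the usual SDE estimate gives
\[
D\le C(t'-t)\big[(1+\ell(t')^2)\d^2+D\big].
\]
Here $C$ does not depend on $\ell$. If $C(t'-t)\le\frac12$, we absorb $D$, and \eqref{zs} at $s=t$ gives $\ell(t)\le C(1+\ell(t'))$. A bounded number of iterations from $T$ shows that $\ell$ is bounded.

\step3 Under \eqref{stable}, we have bounded $\pa_x^{j+1}V$ and $\pa_x^j\pa_\mu V$, $j=0,1,2$, on $(t_*,T]$. So Theorem \ref{thm-local} applies to the terminal condition $V(t,\cdot)\in\cC^\infty_b$, with $\e_0$ independent of $t$. Take $t<t_*+\e_0/2$ and join the two solutions. The result is smooth across $t$, because \eqref{master} expresses the time derivatives through the others. This is the required extension.

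Conversely, if $V$ extends, then \eqref{MKV} has uniformly Lipschitz coefficients on $[t_*,T]$, and \eqref{stable} follows.
\end{proof}

\section{Global well-posedness}\label{sect-global}

We keep the notation of Section \ref{sect-criterion}, and let $\a^i$ be the equilibrium controls. We verify \eqref{stable} under each monotonicity condition.

\subsection{Lasry-Lions monotonicity}

Monotonicity controls the difference of two equilibrium feedbacks. To control the difference of the flows one needs regular feedbacks, while Theorem \ref{thm-criterion} (ii) gives regularity only once $V$ is known to be uniformly continuous. The following lemma, proved in Section \ref{sect-appendix}, breaks this circle.

\begin{lem}\label{lem-Feller}
Fix a flow generated by \eqref{MKV}. Let $P_{r,s}(x)$ be the conditional law at time $s$, given $\cF_T^0$, of the solution of \eqref{X} started from $x$ at time $r$. There is a modulus $\varpi_0$ such that
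\[
\E_r\,W_1\big(P_{r,s}(x),P_{r,s}(x')\big)\le\varpi_0(|x-x'|).
\]
It depends only on $d,T,\lambda,\Lambda,\si^0$ and $\sup|\bar b|$, and not on the Lipschitz constants of $\bar b,\bar\si$.
\end{lem}

\begin{prop}\label{prop-LL}
Under Assumption \ref{assum-data} and {\rm(LL)}, every smooth solution on $(t_*,T]$ satisfies \eqref{stable}.
\end{prop}

\begin{proof}
We proceed in three steps.

\step1 Put $\mathcal I:=\E\int_t^T\big(|\bar b_s^1-\bar b_s^2|^2+|\bar\si^1_s-\bar\si^2_s|^2\big)(X^2_s)ds$. The dynamics do not involve the flow, so each $(X^i,\a^i)$ is admissible for both flows. By \eqref{verify} with $\cR=0$, \eqref{gap} and Theorem \ref{thm-criterion} (i),
\begin{align*}
J(m^1;X^2,\a^2)-J(m^2;X^2,\a^2)&\ge\E[z_t(\xi^2)]+c\,\mathcal I,\\
J(m^2;X^1,\a^1)-J(m^1;X^1,\a^1)&\ge-\E[z_t(\xi^1)].
\end{align*}
The terms with $f_0$ cancel in each line. By the monotonicity of $f_1$ and $g$, the sum of the left sides is nonpositive. Hence
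\begin{equation}\label{LLest}
\mathcal I\le C\|\pa_xz_t\|_0\,W_1(\mu^1,\mu^2).
\end{equation}

\step2 We show that $V$ is uniformly continuous in $\mu$. Choose $\xi^1,\xi^2$ with $\E|\xi^1-\xi^2|=W_1(\mu^1,\mu^2)=:\d$. Since $\pa_xV$ is bounded, $\mathcal I\le C\d$. Fix $\tau>0$ and put $r:=t+\tau$. The coefficients are bounded, so
\[
\E\,W_1(m^1_s,m_s^2)\le\E|X^1_s-X_s^2|\le\d+C\sqrt\tau,\qquad t\le s\le r\wedge T.
\]
Suppose $r<T$ and let $s\ge r$. Let $\hat X$ solve \eqref{X} with coefficients $(\bar b^1,\bar\si^1)$, from $X_r^2$ at time $r$, and let $\hat m_s$ be its conditional law. With $P$ the kernel of these coefficients,
\[
m^1_s=\E[P_{r,s}(X_r^1)|\cF_T^0],\qquad\hat m_s=\E[P_{r,s}(X_r^2)|\cF^0_T].
\]
The convexity of $W_1$, Lemma \ref{lem-Feller} and Jensen's inequality give $\E W_1(m_s^1,\hat m_s)\le\varpi_0(\d+C\sqrt\tau)$.

On $[t_*+\tau,T]$ the solution $V$ is smooth. So on $[r,T]$ the coefficients are Lipschitz continuous in $x$, with a constant that depends on $\tau$ but not on $t$ or $\mu^1$. Therefore $\E|\hat X_s-X_s^2|^2\le C_\tau\mathcal I\le C_\tau\d$. Combining these estimates with \eqref{z0},
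\[
\|z_t\|_0\le C\inf_{\tau>0}\Big[\d+\sqrt\tau+\varpi_0(\d+C\sqrt\tau)+C_\tau\sqrt\d\Big].
\]
The right side is concave and nondecreasing in $\d$, and tends to $0$ as $\d\to0$. Since $W_1\le W_2$, Theorem \ref{thm-criterion} (ii) applies.

\step3 Now $\bar b,\bar\si$ are uniformly Lipschitz continuous in $x$, and \eqref{z2} holds. Choose $\xi^1,\xi^2$ optimal for $\d:=W_2(\mu^1,\mu^2)$ and put $D:=\sup_s\E|X_s^1-X^2_s|^2$. By \eqref{z2}, $\|z_t\|_2\le C\sqrt D$. The usual SDE estimate and \eqref{LLest} give
\[
D\le C(\d^2+\mathcal I)\le C\d^2+C\d\sqrt D.
\]
Thus $D\le C\d^2$, which implies \eqref{stable}.
\end{proof}

\subsection{Displacement monotonicity}

\begin{prop}\label{prop-D}
Under Assumption \ref{assum-data} and {\rm(D)}, every smooth solution on $(t_*,T]$ satisfies \eqref{stable}.
\end{prop}

\begin{proof}
We follow the computation of \cite{JT}. Along each equilibrium, $Y_s:=\pa_xV(s,X_s,m_s)$ satisfies \eqref{Yn} with $n=1$. Since $\si^0$ is constant and $\pa_xH=\pa_xf$ at the minimizer, its drift is $-\pa_xf(X_s,\a_s,m_s)$. Let $Z_s=\pa_{xx}V\bar\si$ be its $dB^1$-coefficient. As $A$ is open, the first order condition for $H$ reads
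\[
\pa_af(X_s,\a_s,m_s)=-\big(Y_s,\tfrac12(Z_s+Z_s^\top)\big).
\]
Let $\D$ denote differences between the two equilibria, and note that $\D X$ has no $dB^0$-term. The It\^o formula for $\D Y\cdot\D X$ gives
\[
\E[\D Y_t\cdot\D\xi]=\E\Big[\D\pa_xg\cdot\D X_T+\int_t^T\big(\D\pa_xf\cdot\D X_s+\D\pa_af\cdot\D\a_s\big)ds\Big]\ge c_0\mathcal I,
\]
where $\mathcal I:=\E\int_t^T|\D\a_s|^2ds$ and we applied (D) conditionally on $\cF_T^0$. Take $\E|\D\xi|^2=W_2^2(\mu^1,\mu^2)=:\d^2$. The dynamics give $\sup_s\E|\D X_s|^2\le C(\d^2+\mathcal I)$. Since $\pa_xf$ and $\pa_xg$ are Lipschitz continuous, also $\E|\D Y_t|^2\le C(\d^2+\mathcal I)$. So $\mathcal I\le C\d(\d^2+\mathcal I)^{1/2}$. Hence $\mathcal I\le C\d^2$, and \eqref{stable} follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-main}]
Let $t_*$ be the infimum of those $t_0\ge0$ for which a smooth solution exists on $[t_0,T]$. By Theorem \ref{thm-local}, $t_*<T$. By Proposition \ref{prop-verify} these solutions agree, so they define a smooth solution on $(t_*,T]$. It satisfies \eqref{stable} by Proposition \ref{prop-LL} or \ref{prop-D}, and so extends past $t_*$ by Theorem \ref{thm-criterion} (iii). Therefore $t_*=0$ and the solution is smooth on $[0,T]$. The remaining assertions are in Proposition \ref{prop-verify}.
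\end{proof}

\section{Classical solutions of stochastic HJB equations}\label{sect-HJB}

We now apply Theorem \ref{thm-EK} to a single controller whose costs depend on the path of $B^0$. Let $B^0$ be the canonical process, and let $\|\omega\|$ denote the uniform norm of a path. A \emph{classical solution} of \eqref{BSPDE} is a pair $(u,v)$ that satisfies the equation for all $(t,x)$, a.s., such that $u$ is continuous in $t$, $\pa^n_xu$ is bounded, and $\E\int_0^T\sup_{|x|\le R}|\pa_x^nv_t|^2dt<\infty$, for all $n\ge0$ and $R>0$.

\begin{thm}\label{thm-HJB}
Let Assumption \ref{assum-data} hold with coefficients independent of $\mu$ and $H(x,0,0)=0$. Let $F_t(x,\omega)$ and $G(x,\omega)$ be bounded, with bounded $x$-derivatives of all orders. Suppose that for a modulus $\varpi$,
\begin{gather*}
|F_t(x,\omega)-F_{t'}(x,\omega')|\le\varpi\big(|t-t'|+\|\omega_{\cdot\wedge t}-\omega'_{\cdot\wedge t'}\|\big),\\
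|G(x,\omega)-G(x,\omega')|\le\varpi(\|\omega-\omega'\|).
\end{gather*}
Then \eqref{BSPDE} with $\cH=H$ has a unique classical solution on $[0,T]$.
\end{thm}

\begin{proof}
The first estimate of Lemma \ref{lem-stability} holds for classical solutions, by the same proof with a localization. This gives uniqueness. We prove existence in three steps.

\step1 Fix $k$ and let $t_i:=iT/k$. In $G$, and in $F_{t_i}$ for $t\in[t_i,t_{i+1})$, replace $\omega$ by its polygonal interpolation at these times, and mollify in the vertices at scale $1/k$. The resulting $G^k,F^k$ have the same bounds in $x$ and the same modulus in $\omega$. They converge to $G,F$ uniformly in $(t,x)$ for every $\omega$.

Let $\Sigma(x)$ be the $2d\times d$ matrix with blocks $\si^0(x)$ and $I$. On $[t_i,t_{i+1}]$, regard the past vertices as parameters and consider the PDE in $(x,y)\in\R^{2d}$
\[
\pa_tU+H(x,\pa_xU,\pa_{xx}U)+\tfrac12\Sigma\Sigma^\top:\pa^2_{(x,y)}U+F^k=0.
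\]
We solve these equations backward in $i$. The terminal value comes from the next interval, or from $G^k$, with the vertex at $t_{i+1}$ set equal to $y$. Each one is a uniformly parabolic Bellman equation. It is the case of \eqref{master} in dimension $2d$ with no common noise and no dependence on $\mu$, so it has a smooth solution by Theorem \ref{thm-main}. The derivatives in $(x,y)$ are bounded uniformly in the parameters by Theorem \ref{thm-EK}. Differences in the parameters solve linear parabolic equations with smooth bounded coefficients, so $U$ is also smooth in the parameters, with bounded derivatives. Thus $(u^k_t,v^k_t):=(U,\pa_yU)(t,\cdot,B^0_t)$ is a smooth solution of \eqref{BSPDE} with costs $F^k,G^k$. Comparison with the zero solution shows that $u^k$ is bounded uniformly in $k$.

\step2 Fix $s$ and two paths $\omega,\omega'$, and continue both after time $s$ by the increments of $B^0$. Evaluating $u^k$ on the two continued paths gives two smooth solutions on $[s,T]$. By Lemma \ref{lem-stability},
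\[
|u^k_s(x,\omega)-u_s^k(x,\omega')|\le(1+T)\,\varpi(\|\omega_{\cdot\wedge s}-\omega'_{\cdot\wedge s}\|).
\]
Taking $\omega'=\omega_{\cdot\wedge t}$ yields \eqref{continuity} with the modulus $\tau\mapsto2(1+T)\varpi(C\sqrt\tau)$. By Theorem \ref{thm-EK}, $\|u^k_t\|_n\le C_n$ uniformly in $k$.

\step3 Let $z:=u^k-u^{k'}$ and $\psi:=v^k-v^{k'}$. By Lemma \ref{lem-stability} and Doob's inequality, $\E\sup_t\|z_t\|_0^2\to0$ as $k,k'\to\infty$. By interpolation the same holds for every $\|\cdot\|_n$. Let $\pi(x):=\exp(-\sqrt{1+|x|^2})$ and apply the It\^o formula to $\sum_{j\le n}\int|\pa_x^jz_t|^2\pi\,dx$. One integration by parts removes $\pa_x^{n+1}\psi$ from the drift, and Young's inequality gives
\[
\E\int_0^T\sum_{j\le n}\int|\pa_x^j\psi_t|^2\pi\,dx\,dt\le C_n\E\Big[\sup_t\|z_t\|^2_{n+2}+\int_0^T\|F_t^k-F_t^{k'}\|^2_ndt\Big]\longrightarrow0.
\]
By the Sobolev embedding, $(u^k,v^k)$ converges with all spatial derivatives, locally uniformly in $x$ and in mean square. The limit is a classical solution.
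\end{proof}

\section{Proof of Lemma \ref{lem-Feller}}\label{sect-appendix}

We use the interior H\"older estimate of Krylov-Safonov \cite{KS} in the following form. Let $\hat b,\hat\si$ be deterministic, continuous, and Lipschitz continuous in space, with $|\hat b|,|\hat\si|,|\hat\si^{-1}|\le M$. Let $\eta^y$ solve $d\eta=\hat b\,ds+\hat\si\,dB^1$ from $y$ at time $r$. There are $C$ and $\nu\in(0,1)$, depending only on $d$ and $M$, such that for $0<\rho\le1$,
\begin{equation}\label{KS}
\big\|\cL_{\eta^y_{r+\rho^2}}-\cL_{\eta^{y'}_{r+\rho^2}}\big\|_{TV}\le C\big(|y-y'|/\rho\big)^\nu.
\end{equation}

Put $\rho:=|x-x'|^{1/2}$ and $r':=r+\rho^2$. The coefficients of \eqref{X} are bounded, so the quantity to be estimated is at most $\rho^2+C\sqrt{s-r}$. This is at most $C(\rho+\rho^2)$ if $\rho^2\ge\frac12$ or $s\le r'$. So assume $0<\rho^2<\frac12$ and $s>r'$.

\step1 We remove the common noise on $[r,r']$ by its stochastic flow
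\[
\varphi_l(y)=y+\int_r^l\si^0(\varphi_{l'}(y))dB^0_{l'}.
\]
This flow is smooth in $y$, see \cite{Kunita}. For each $j\ge0$, the usual moment estimates give $\E_r\sup_{r\le l\le r'}|\pa_y^j(\varphi_l(y)-y)|^2\le C_j\rho^2$, uniformly in $y$. Let $O$ be the closed unit ball around $x$, and $\tau$ the first time at which $\|\varphi_l-\mathrm{id}\|_{C^3(O)}\ge\frac12$. By the Sobolev embedding and Chebyshev's inequality, $\E_r[\mathbf 1_{\{\tau\le r'\}}]\le C\rho^2$.

For $l\le\tau$ and $y\in O$, define
\[
\hat\si_l:=(\pa_y\varphi_l)^{-1}\bar\si_l(\varphi_l),\qquad\hat b_l:=(\pa_y\varphi_l)^{-1}\Big[\bar b_l(\varphi_l)-\frac12\sum_{i,j}(\hat\si_l\hat\si_l^\top)_{ij}\pa_{y_iy_j}\varphi_l\Big].
\]
Extend them by stopping at $\tau$ and by projecting $y$ onto $O$. These fields are $\dbF^0$-adapted. For each fixed path of $B^0$ they satisfy the hypotheses of \eqref{KS}, with $M$ depending only on $d,\lambda,\Lambda$ and $\sup|\bar b|$.

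Let $\eta^y$ be the corresponding solution, for $y=x,x'$. By the It\^o-Wentzell formula, $\varphi_l(\eta^y_l)$ solves \eqref{X} until $\tau$ or until $\eta^y$ leaves $O$. Given $\cF^0_T$, the probability of leaving $O$ before $r'$ is at most $C\rho$. The map $\varphi_{r'}$ is $\cF^0_T$-measurable and the same for both starting points. Applying \eqref{KS} for each fixed path of $B^0$, we obtain
\[
\E_r\|P_{r,r'}(x)-P_{r,r'}(x')\|_{TV}\le C(\rho^\nu+\rho+\rho^2)\le C\rho^\nu.
\]

\step2 Given $\cF_T^0$, the increments of $B^1$ remain independent. So $P_{r,s}(x)=\int P_{r',s}(y)\,P_{r,r'}(x)(dy)$, and the above bound also holds at time $s$. For any $\mu,\mu'\in\cP_2$,
\[
W_1(\mu,\mu')\le\int|y-x|\,|\mu-\mu'|(dy)\le\|\mu-\mu'\|_{TV}^{1/2}\Big(\int|y-x|^2(\mu+\mu')(dy)\Big)^{1/2}.
\]
For $\mu=P_{r,s}(x)$ and $\mu'=P_{r,s}(x')$, the last integral has conditional mean at most $C$. The Cauchy-Schwarz inequality gives the bound $C\rho^{\nu/2}$. The lemma follows with $\varpi_0(\d)=C(\d^{\nu/4}+\d)$.\qed

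\begin{thebibliography}{99}\small

\bibitem{CS} L. Caffarelli and L. Silvestre, On the Evans-Krylov theorem, \emph{Proc. Amer. Math. Soc.} 138 (2010), 263--265.

\bibitem{CDLL} P. Cardaliaguet, F. Delarue, J.-M. Lasry and P.-L. Lions, \emph{The Master Equation and the Convergence Problem in Mean Field Games}, Ann. of Math. Stud. 201, Princeton University Press, 2019.

\bibitem{CD} R. Carmona and F. Delarue, \emph{Probabilistic Theory of Mean Field Games with Applications II}, Springer, 2018.

\bibitem{CCD} J.-F. Chassagneux, D. Crisan and F. Delarue, A probabilistic approach to classical solutions of the master equation for large population equilibria, \emph{Mem. Amer. Math. Soc.} 280 (2022).

\bibitem{CJK} I. Chowdhury, E. R. Jakobsen and M. Krupski, On fully nonlinear parabolic mean field games with nonlocal and local diffusions, arXiv:2104.06985.

\bibitem{Evans} L. C. Evans, Classical solutions of fully nonlinear, convex, second-order elliptic equations, \emph{Comm. Pure Appl. Math.} 35 (1982), 333--363.

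\bibitem{GMMZ} W. Gangbo, A. R. M\'esz\'aros, C. Mou and J. Zhang, Mean field games master equations with nonseparable Hamiltonians and displacement monotonicity, \emph{Ann. Probab.} 50 (2022), 2178--2217.

\bibitem{HR} J. Harter and A. Richou, A stability approach for solving multidimensional quadratic BSDEs, arXiv:1606.08627.

\bibitem{HMC} M. Huang, R. P. Malham\'e and P. E. Caines, Large population stochastic dynamic games: closed-loop McKean-Vlasov systems and the Nash certainty equivalence principle, \emph{Commun. Inf. Syst.} 6 (2006), 221--251.

\bibitem{IR} V. Ignazio and M. Ricciardi, A second-order mean field games model with controlled diffusion, arXiv:2407.20826.

\bibitem{Jackson} J. Jackson, On quasilinear parabolic systems and FBSDEs of quadratic growth, arXiv:2206.08334.

\bibitem{JT} J. Jackson and L. Tangpi, Quantitative convergence for displacement monotone mean field games with controlled volatility, arXiv:2304.04543.

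\bibitem{Krylov} N. V. Krylov, Boundedly inhomogeneous elliptic and parabolic equations, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 46 (1982), 487--523.

\bibitem{KS} N. V. Krylov and M. V. Safonov, A certain property of solutions of parabolic equations with measurable coefficients, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 44 (1980), 161--175.

\bibitem{Kunita} H. Kunita, \emph{Stochastic Flows and Stochastic Differential Equations}, Cambridge University Press, 1990.

\bibitem{Lacker} D. Lacker, Mean field games via controlled martingale problems: existence of Markovian equilibria, \emph{Stochastic Process. Appl.} 125 (2015), 2856--2894.

\bibitem{LL} J.-M. Lasry and P.-L. Lions, Mean field games, \emph{Jpn. J. Math.} 2 (2007), 229--260.

\bibitem{LTY} Y. Li, S. Tang and Y. Ye, Uniform spatial Schauder estimates for general backward stochastic partial differential equations with random coefficients, arXiv:2611.22285.

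\bibitem{MZZ} C. Mou, J. Zhang and J. Zhou, Second-order monotonicity conditions and mean field games with volatility control, arXiv:2503.10097.

\bibitem{MZZlocal} C. Mou, J. Zhang and J. Zhou, Local well-posedness of general mean field game master equations, arXiv:2606.29132.

\bibitem{Peng} S. Peng, Stochastic Hamilton-Jacobi-Bellman equations, \emph{SIAM J. Control Optim.} 30 (1992), 284--304.

\bibitem{Qiu1} J. Qiu, Weak solution for a class of fully nonlinear stochastic Hamilton-Jacobi-Bellman equations, \emph{Stochastic Process. Appl.} 127 (2017), 1926--1959.

\bibitem{Qiu2} J. Qiu, Existence and uniqueness of viscosity solutions for stochastic Hamilton-Jacobi-Bellman equations, arXiv:2610.10806.

\end{thebibliography}
\end{document}
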